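\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem*{compactness}{Compactness Theorem}
\newtheorem*{groups}{Linear Bound for Groups}
\newtheorem*{manifolds}{Linear Bound for Manifolds}
\newtheorem*{lengtharea}{Length--Area Inequality}
\newtheorem*{filling}{Filling Inequality}
\newtheorem*{cone}{Cone Inequality}
\newtheorem*{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\area{\textnormal{area}}
\def\vol{\textnormal{vol}}
\def\str{\textnormal{stretch}}
\def\til{\tilde}
\newcommand{\mean}[1]{\Bigl\langle #1 \Bigr\rangle}

\begin{document}

\title[Cuts, cones, and compactness]{Cuts, cones, and the compactness theorems of Thurston and Paulin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
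The compactness theorems of Thurston and Paulin bound the displacement of a rigid hyperbolic group
acting on a hyperbolic space, but do not estimate the bound. We show that it is linear in the index for
subgroups of finite index, and linear in the volume for negatively curved manifolds. For example, every
homotopy equivalence $M\to N$ between closed manifolds of dimension $n\ge 3$ with curvature in $[-b^2,-1]$
is homotopic to a map $f$ with $\int_M|df|\le C\,\vol(M)$, where $C$ depends only on $n$ and $b$.
When $N$ is hyperbolic the underlying estimate has a sharp form: on average, a $\pi_1$-injective map
stretches long geodesics no more than it stretches area.
\end{abstract}

\maketitle

\section{Compactness theorems}

Let $G$ be a hyperbolic group with a finite symmetric generating set $S$. We call $G$ {\em rigid} if
$\partial G$ is nonempty, connected, and without local cut points. By Bowditch \cite{Bowditch}, these are
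the one-ended hyperbolic groups which are not virtually surface groups and do not split over a two-ended
subgroup. They include the fundamental groups of closed negatively curved manifolds of dimension at least $3$,
and of compact hyperbolic $3$-manifolds with totally geodesic boundary, and every hyperbolic group whose
boundary is a Menger curve.

\smallskip

Thurston \cite{Thurston} proved the following for acylindrical $3$-manifold groups acting on $\H^3$.
The general case combines the limiting arguments of Bestvina \cite{Bestvina} and Paulin \cite{Paulin}
with Rips' theory of $\R$-trees \cite{Bestvina_Feighn}.

\begin{compactness}
Let $G$ be rigid. Let $G'$ be either a hyperbolic group acting on its Cayley graph $X$, or the isometry
group of $X=\H^m$. There is a constant $L$ such that for every discrete faithful representation $G\to G'$,
some point of $X$ is moved at most $L$ by every element of $S$.
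\end{compactness}

This theorem explains why $\mathrm{Out}(G)$ is finite. Variants of it make Sela's isomorphism algorithm
terminate \cite{Sela}, and give Belegradek's substitute for Mostow rigidity in variable curvature
\cite{Belegradek}. All of these arguments proceed by contradiction, one group at a time. They leave open
the problem of how $L$ depends on the size of the group: how does it grow under passage to finite covers,
or with the volume of a manifold? We know of no earlier estimate in this generality.
We answer both questions, with bounds of the optimal order.

\begin{definition}
Let $\delta\ge 1$, and let $V$ be a function on $(0,\infty)$. A {\em $(\delta,V)$-space} is a proper geodesic
$\delta$-hyperbolic space with a Borel measure, in which every open ball of radius $\delta$ has measure at
least $1$, and every ball of radius $r$ has measure at most $V(r)$. Actions on such a space are
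by measure-preserving isometries. An action of $H$ is {\em proper} if $\{h: d(x,hx)\le r\}$ is always finite.
\end{definition}

Hyperbolic graphs of bounded valence are examples. So are Hadamard manifolds with curvature in $[-b^2,-1]$,
for which $\delta$ and $V$ depend only on $b$ and the dimension. A proper action may have parabolics,
short translations, or distorted orbits.

\begin{groups}
Let $G$ be rigid. There is a constant $L=L(G,S,\delta,V)$ such that whenever a finite index subgroup $H$
of $G$ acts properly on a $(\delta,V)$-space $X$, there is an $H$-equivariant map $F:G\to X$ with
$$\sum_{g\in H\backslash G}\ \sum_{s\in S} d(F(g),F(gs))\le L\cdot[G:H].$$
\end{groups}

\begin{manifolds}
Let $M$ be a closed manifold of dimension $n\ge3$ and $N$ a complete manifold of dimension $m$, both with
curvature in $[-b^2,-1]$. Every $\pi_1$-injective map $M\to N$ is homotopic to a Lipschitz map $f$ with
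$$\int_M|df|\le C\,\vol(M)\qquad\text{and}\qquad \sup|df|\le C\,\iota^{-n}\,\vol(M).$$
Here $C$ depends only on $n$, $m$ and $b$, and $\iota$ is the minimum of $1$ and the injectivity radius of $M$.
\end{manifolds}

In other words, the {\em average} displacement is bounded independently of the topology. The case $H=G$
is the Compactness Theorem. The action of $H$ on the Cayley graph of $G$, and the identity map of $M$,
show that the sum and the integral cannot grow more slowly than linearly.

\begin{example}
Let $M$ be a triangulated compact hyperbolic $3$-manifold with totally geodesic boundary, and $M'$ a cover of
degree $k$. Every $\pi_1$-injective map from $M'$ to a hyperbolic $3$-manifold can be homotoped so that the
image of the $1$-skeleton has total length at most $Lk$, where $L$ depends only on $M$ and its triangulation.
\end{example}

The bound for groups has an algorithmic consequence.

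\begin{corollary}
Fix a rigid group $G$ and a hyperbolic group $G'$.
\begin{enumerate}
\item There is a constant $C$ such that a subgroup of index $k$ in $G$ has at most $C^k$ conjugacy classes of
embeddings in $G'$.
\item Suppose $G'$ is also rigid. The isomorphism problem for finite index subgroups $H\le G$ and $H'\le G'$,
given by their coset tables, is in \textnormal{NP}.
\end{enumerate}
\end{corollary}
\begin{proof}
Given an embedding $\phi:H\to G'$, take $F$ as above. After increasing $L$, we may assume it has values in $G'$.
Label the edge $(Hg,s)$ of the Schreier graph by $F(g)^{-1}F(gs)$. These $k|S|$ labels have total length at
most $Lk$, and they determine $\phi$ up to conjugacy. This proves (1).

For (2), let both indices be at most $k$, and let $\phi:H\to H'$ be an isomorphism. After composing with an inner
automorphism of $H'$ we have $|F(1)|\le k$. Then $|\phi(x)|=|F(x)F(1)^{-1}|\le O(k)|x|$ for $x\in H$.
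In the same way, there is an $h\in H$ for which $y\mapsto h\phi^{-1}(y)h^{-1}$ multiplies lengths by at most
$O(k)$. So conjugation by $h$ multiplies the lengths of elements of $H$ by at most $O(k^2)$. Fix two independent
elements of infinite order in $G$. Each has a positive power in $H$ with exponent at most $k$, and this power
moves the vertex $h^{-1}$ a distance $O(k^3)$. Hence $h^{-1}$ is within $O(k^3)$ of both axes, and $|h|=O(k^3)$.
Thus $\phi$ and $\phi^{-1}$ both take Schreier generators to words of polynomial length. Using
Reidemeister--Schreier rewriting and Dehn's algorithm, one checks in polynomial time that such words define
mutually inverse homomorphisms.
\end{proof}

Here is the idea of the proof. Distance in $X$ can be measured by counting crossings with a family of bounded
{\em cuts}; one should think of totally geodesic disks of codimension one in $\H^m$. A large geodesic triangle
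crosses many cuts, but since it is thin it links the rims of comparatively few. We pull back one cut to the
universal cover of the source, where it is still bounded, and replace it by a {\em cone} on its rim. Then we
sum over all cuts. The subgroup $H$ enters only in this last sum, which is why the constants do not depend on it.
The coning is carried out in \S~\ref{filling_section} and the summation in \S~\ref{averaging_section}.
In \S~\ref{sharp_section} we find the sharp constant for hyperbolic targets.

\begin{remark}
The principle that a bound on area forces a bound on length is Thurston's \cite{Thurston}.
Pulling back patterns from a hyperbolic target goes back to Rips--Sela \cite{Rips_Sela} and
Delzant \cite{Delzant}. Lazarovich \cite{Lazarovich} applied this technique to finite index subgroups,
using Mineyev's bicombing \cite{Mineyev}, to compare index with topological complexity. Our cuts are a crude
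substitute for that bicombing.
\end{remark}

\begin{remark}
For manifolds, every constant below could be computed. For groups, the dependence of $L$ on the ambient group
$G$ comes from a compactness argument in $\partial G$. We therefore do {\em not} obtain a complexity bound for
the isomorphism problem when $G$ itself varies.
\end{remark}

\section{Filling}\label{filling_section}

In this section and the next, $Y$ denotes one of two spaces: a rigid group $G$, with its word metric and counting
measure, or a Hadamard manifold of dimension $n\ge3$ with curvature in $[-b^2,-1]$, with its Riemannian measure.
A constant {\em depends only on $Y$} if it depends only on $(G,S)$, respectively on $(n,b)$.
We write $\|\cdot\|$ for $L^1$ norms.

A {\em cochain} is a bounded antisymmetric Borel function $c$ on $Y\times Y$. It is {\em localized} if for each $r$,
the pairs with $d(x,y)\le r$ and $c(x,y)\ne0$ form a bounded set. Write $du(x,y)=u(y)-u(x)$ for a function $u$, and
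$$dc(x,y,w)=c(x,y)+c(y,w)+c(w,x).$$
Let $|c|_r$ be the integral of $|c|$ over pairs at distance at most $r$, and $|dc|_r$ the integral of $|dc|$
over triples of diameter at most $r$.

\begin{filling}
For each $r$ there are $r'$ and $\kappa$, depending only on $r$ and $Y$, such that every localized cochain satisfies
$$\inf_{u\in L^1(Y)}|c-du|_r\le\kappa\,|dc|_{r'}.$$
\end{filling}

It suffices to take $r=1$, because of the {\em chaining} estimate
\begin{equation}\label{chaining}
|c|_r\le C(r)\bigl(|c|_1+|dc|_{r+1}\bigr),
\end{equation}
which holds for any antisymmetric $c$. In a group this follows by subdividing geodesics. In a manifold, if $r\ge1$ and
$d(x,y)\le r+1/2$, then $B(x,r)\cap B(y,1)$ contains a ball of radius $1/4$. Average the inequality
$|c(x,y)|\le|c(x,w)|+|c(w,y)|+|dc(x,y,w)|$ over $w$ in this intersection, integrate over $x$ and $y$, and induct.

For manifolds we use a form of the classical linear isoperimetric inequality. Norms of forms are Euclidean.

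\begin{cone}
Let $\alpha$ be a smooth compactly supported $1$-form on a Hadamard manifold of dimension $n\ge3$ and curvature at most $-1$.
Fix a point $o$. There is a bounded compactly supported function $u$, smooth away from $o$, with
$$\|\alpha-du\|\le\|d\alpha\|/(n-2).$$
\end{cone}
\begin{proof}
In polar coordinates about $o$, set $u(t,\theta)=-\int_t^\infty\alpha(\partial_s)\,ds$. Then $\alpha-du$ vanishes
on $\partial_t$, and on a coordinate field $J$ tangent to the spheres its value is
$-\int_t^\infty d\alpha(\partial_s,J)\,ds$. Let $j(t,\theta)\,dt\,d\theta$ be the volume element, and let $A$ be the
derivative of radial projection from the sphere of radius $t$ to the sphere of radius $s>t$. Each of the $n-1$ singular
values of $A$ is at least $e^{s-t}$, and their product is $j(s,\theta)/j(t,\theta)$. This bounds the largest one, and gives
$$|\alpha-du|(t,\theta)\,j(t,\theta)\le\int_t^\infty e^{-(n-2)(s-t)}\,|d\alpha|(s,\theta)\,j(s,\theta)\,ds.$$
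Now integrate over $t$ and $\theta$.
\end{proof}

The Filling Inequality for manifolds follows by smoothing:

\begin{proof}
Normalize a bump function of the distance to obtain a smooth kernel $\varphi(x,a)\ge0$, supported where $d(x,a)<1$, with
$\int\varphi(x,a)\,da=1$ and with $\varphi$ and $d_x\varphi$ bounded in terms of $n$ and $b$. Define
$$v(x)=\int c(x,a)\,\varphi(x,a)\,da,\qquad
\alpha_x=\iint c(a,a')\,\varphi(x,a)\,d_x\varphi(x,a')\,da\,da'.$$
The form $\alpha$ is smooth and compactly supported. Since $\int d_x\varphi(x,a)\,da=0$,
$$d\alpha_x=\iint dc(x,a,a')\,d_x\varphi(x,a)\wedge d_x\varphi(x,a')\,da\,da',$$
so $\|d\alpha\|\le C|dc|_2$.

Given $x,y$ with $d(x,y)\le1$, put $g(w)=\int c(x,a)\varphi(w,a)\,da$. Then $g(x)=v(x)$, and
\begin{align*}
g(y)&=c(x,y)+v(y)-\int dc(x,y,a)\,\varphi(y,a)\,da,\\
\alpha_w-dg_w&=\iint dc(x,a,a')\,\varphi(w,a)\,d_w\varphi(w,a')\,da\,da'.
\end{align*}
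Integrating the last line along $[x,y]$, we see that the cochain $c_\alpha(x,y)=\int_{[x,y]}\alpha$ satisfies
$|c+dv-c_\alpha|_1\le C|dc|_4$. Finally, let $u$ be given by the Cone Inequality. The geodesic flow preserves Liouville
measure, and the Jacobian of the exponential map is bounded on the unit ball. Therefore
$|c_\alpha-du|_1\le C\|\alpha-du\|\le C|dc|_2$, and $u-v$ is the required function.
\end{proof}

In a group there is no Jacobian. Instead we push each edge away from the identity, and divide it among many disjoint paths.
(Mackay \cite{Mackay} used the abundance of disjoint arcs in $\partial G$ to bound its conformal dimension from below.)

\begin{proof}
Gromov products without a subscript are based at $1$. For $\xi\in\partial G$, fix a geodesic ray $\xi(t)$ from $1$ to $\xi$.
The boundary is locally connected \cite{Bestvina_Mess, Swarup}. Since it has no local cut points, a connected open
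subset remains path connected after the removal of finitely many points.

\smallskip

{\noindent \bf directions:} Fix disjoint infinite closed sets $U_1,U_2\subset\partial G$. By hyperbolicity there is a $D_0$
such that for each $p\in G$ we can choose $i(p)\in\{1,2\}$ with $(\xi|p)\le D_0$ for all $\xi\in U_{i(p)}$.
For $s\in S$, both $U_{i(p)}$ and $sU_{i(s^{-1}p)}$ then lie in the set $K_p=\{\xi:(\xi|p)\le D_0+1\}$.

There are a constant $D$ and a finite collection of connected open sets $\Omega\subset\partial G$, such that for each
$p\in G$ one of them, $\Omega_p$, satisfies
\begin{equation}\label{away}
K_p\subset\Omega_p\subset\{\xi:(\xi|p)\le D\}.
\end{equation}
Indeed, let $p_0\in\partial G$. For $p$ near $p_0$, all the $K_p$ lie in one compact subset of $\partial G-\{p_0\}$,
and hence in one connected open set whose closure misses $p_0$. This set satisfies (\ref{away}), for some $D$, whenever $p$ is
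in a small enough neighborhood of $p_0$. Finitely many such neighborhoods contain all but finitely many $p\in G$.
For the remaining $p$, take $\Omega_p=\partial G$.

\smallskip

{\noindent \bf disjoint paths:} Let $\Omega(t)$ be the subgraph of the Cayley graph spanned by the vertices within
distance $\lambda$ of $\{\xi(t):\xi\in\Omega\}$. Here $\lambda$ is a constant, depending only on $(G,S)$, such that
$d(\xi(t),\xi'(t))\le\lambda$ whenever $(\xi|\xi')\ge t$, and $d(s\cdot\xi(t),(s\xi)(t))\le\lambda$ for $s\in S$.
Given $k$, choose sets $A_i\subset U_i$ of $k$ points, and put $A_i(t)=\{\xi(t):\xi\in A_i\}$.
Suppose $A_i$ and $sA_j$ lie in $\Omega$. We claim that for all large $t$ there are $k$ disjoint paths in $\Omega(t)$ from
$A_i(t)$ to $s\cdot A_j(t)$.

If not, then by Menger's theorem, for infinitely many $t$ these sets are separated in $\Omega(t)$ by a set $W_t$ of fewer
than $k$ vertices. Along a subsequence, $W_t$ converges to a set $W\subset\partial G$ of fewer than $k$ points. Join a point
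of $A_i-W$ to a point of $sA_j-W$ by a path $\gamma$ in $\Omega-W$. A fine subdivision of $\gamma$ gives a path from $A_i(t)$ to
$s\cdot A_j(t)$ which stays within $\lambda$ of $\{\xi(t):\xi\in\gamma\}$. Since $\gamma$ is compact and misses $W$, this path
misses $W_t$ for large $t$. This contradiction proves the claim. There are only finitely many choices of $(\Omega,i,j,s)$,
so one $t=t(k)$ works for all of them.

\smallskip

{\noindent \bf pushing:} For $x\in G$ put $A_x=x\cdot A_{i(x^{-1})}(t)$. Orient each edge of the Cayley graph. For an edge
$e=(x,xs)$, the claim gives $k$ disjoint simple paths from $A_x$ to $A_{xs}$ inside $x\cdot\Omega_{x^{-1}}(t)$. Let $Te$ be their
average. It is a $1$-chain whose coefficients have absolute value at most $1/k$.

By (\ref{away}), every vertex $w$ of these paths satisfies $|d(x,w)-t|\le\lambda$ and $(1|w)_x\le D'$, where $D'$ does not
depend on $k$ or $t$. So $x$ is uniformly close to a geodesic from $w$ to $1$, and its position along that geodesic is
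known up to a uniform error. Consequently each edge lies in the support of $Te$ for at most $\nu$ edges $e$, where
{\em $\nu$ does not depend on $k$ or $t$}. Fix $k=2\nu$. Then
\begin{equation}\label{half}
\sum_e|c(Te)|\le\frac12\sum_e|c(e)|.
\end{equation}

For each $x$ and each $a\in A_x$ choose a geodesic $[x,a]$, and let $u(x)$ be minus the average of $c([x,a])$ over $a\in A_x$.
Here $c$ is evaluated on chains edge by edge. The function $u$ has finite support. For $e=(x,xs)$, the quantity
$c(e)-du(e)-c(Te)$ is the average of the values of $c$ on $k$ loops based at $x$. These loops have length at most some
$r'$, depending only on $(G,S)$. Coning each loop to $x$ and using (\ref{half}), we obtain
$$|c-du|_1\le\tfrac12|c|_1+C|dc|_{r'}.$$
The cochain $c-du$ is localized and has the same coboundary as $c$, so we may iterate. This proves the inequality with $\kappa=2C$.
\end{proof}

\section{Averaging}\label{averaging_section}

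Let $H$ be a finite index subgroup of $G$ acting on $Y=G$, or let $H=\pi_1(M)$ acting on $Y=\til M$. In either case the action
is free and cocompact. We write $\langle\,\cdot\,\rangle$ for the mean over $x\in H\backslash Y$ of an invariant function.
Suppose that $H$ acts properly on a $(\delta,V)$-space $X$. Call $F:Y\to X$ {\em admissible} if it is equivariant, Borel, and
bounded on bounded sets. Admissible maps exist, and under such a map bounded sets have bounded preimages. Put
$$E_r(F)=\mean{\int_{B(x,r)}d(Fx,Fy)\,dy},$$
where balls in $Y$ are closed. The proof of (\ref{chaining}) shows that $E_r\le C(r)E_1$. Our goal is to bound $\inf_FE_1(F)$ in
terms of $Y$, $\delta$ and $V$.

Below, $K$ denotes constants depending only on $\delta$ and $V$. Errors written $O(\delta)$ are bounded by an absolute multiple
of $\delta$; they all come from approximating a bounded number of geodesic segments by a tree. We need four ingredients.

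\smallskip

{\noindent \bf cuts:} Give $Z=X\times X$ the product measure. Fix $\ell$, a large absolute multiple of $\delta$, and let $R\ge100\ell$.
We construct an isometry-invariant Borel function $q_\zeta(a_1,a_2)$ of $\zeta\in Z$ and $a_1,a_2\in X$. It is bounded, it is
antisymmetric in $a_1,a_2$, and it vanishes unless both coordinates of $\zeta$ are within $O(\delta)$ of $[a_1,a_2]$.
Regarded as an element of $L^1(Z)$, it satisfies
\begin{align}
\|q(a_1,a_2)\|&\le K\,d(a_1,a_2),\label{q1}\\
\|dq(a_1,a_2,a_3)\|&\le K\Bigl(R+\frac{d(a_1,a_2)+d(a_2,a_3)}R\Bigr),\label{q2}\\
\bigl|(a_2|a_3)_{a_1}-(a_2|a_4)_{a_1}\bigr|&\le K\Bigl(R+\int_Z\min\bigl(|q(a_1,a_2)|,|q(a_3,a_4)|\bigr)\Bigr).\label{q3}
\end{align}

For a geodesic $\sigma:[-R,R]\to X$, put $s_\sigma(a)=\frac12\bigl(d(a,\sigma(-R))-d(a,\sigma(R))\bigr)$. This function is
$1$-Lipschitz, takes values in $[-R,R]$, and is within $O(\delta)$ of the parameter of the nearest point of $\sigma$ to $a$.
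Say that $\sigma$ {\em passes through} $\zeta=(z,z')$ if $d(z,\sigma(-\ell))<\delta$ and $d(z',\sigma(\ell))<\delta$. Define
$$w_\zeta(a_1,a_2)=\sup_\sigma\Bigl(\frac{s_\sigma(a_2)-s_\sigma(a_1)}R-\frac32\Bigr)_+,$$
where $\sigma$ ranges over geodesics passing through $\zeta$, and an empty supremum is $0$. This is lower semicontinuous, with
values in $[0,1/2]$. Set $q_\zeta(a_1,a_2)=w_\zeta(a_1,a_2)-w_\zeta(a_2,a_1)$.

Suppose $w_\zeta(a_1,a_2)>0$. Then $d(a_1,a_2)>R$, and some $\sigma$ through $\zeta$ has $s_\sigma(a_1)<-R/2$ and $s_\sigma(a_2)>R/2$.
So $[a_1,a_2]$ passes within $O(\delta)$ of $z$ and then of $z'$, and $d(a_1,z')-d(a_1,z)=2\ell+O(\delta)$. This gives the statement about
supports, and (\ref{q1}). It also shows that $w_\zeta(a_1,a_2)$ and $w_\zeta(a_2,a_1)$ are never both positive.

For (\ref{q2}), we need only consider those $\zeta$ for which $z$ is within $O(\delta)$ of the triangle and $d(z,z')\le 2\ell+2\delta$. Those with
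$z$ within $3R$ of the center of the triangle have measure at most $KR$. Any other $z$ is near one leg, say the leg ending at $a_2$.
Then every $\sigma$ through $\zeta$ is at distance at least $R$ from $[a_1,a_3]$, so $s_\sigma(a_1)=s_\sigma(a_3)+O(\delta)$.
Hence $q_\zeta(a_3,a_1)=0$ and $|q_\zeta(a_1,a_2)-q_\zeta(a_3,a_2)|\le O(\delta)/R$. Integrating along the legs gives (\ref{q2}).

The left side $\Delta$ of (\ref{q3}) is, up to $O(\delta)$, the distance between the projections of $a_3$ and $a_4$ to $[a_1,a_2]$. Let
$\sigma$ be a subsegment of $[a_1,a_2]$ of length $2R$ between these projections. Every $\zeta$ through which it passes has
$|q_\zeta(a_1,a_2)|=1/2$ and $|q_\zeta(a_3,a_4)|\ge1/4$, and these $\zeta$ have measure at least $1$. Sliding $\sigma$ in steps of $2\delta$
gives at least $(\Delta-2R-O(\delta))/2\delta$ disjoint such sets. This proves (\ref{q3}).

\smallskip

{\noindent \bf centers:} A triple $(a_1,a_2,a_3)$ has a center $o$, well defined up to $O(\delta)$. If $a_3$ is replaced by $a_4$, the
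center moves by the left side of (\ref{q3}), up to $O(\delta)$. The continuous function
$$\rho(a;a_1,a_2,a_3)=(a_1|a_2)_a+(a_2|a_3)_a+(a_3|a_1)_a$$
lies between $d(a,o)-O(\delta)$ and $3d(a,o)+O(\delta)$.

\smallskip

{\noindent \bf random walk:} For each $\eta>0$ there is a symmetric $H$-invariant Markov kernel $p(x,y)$ on $Y$, whose operator $P$ has
norm at most $\eta$ on $L^2(Y)$. Its range and its values are bounded above, and its values on pairs with $d(x,y)\le1$ are bounded below, by
positive constants depending only on $Y$ and $\eta$.

In a group, take a power of the lazy simple random walk; since $G$ is nonamenable, Kesten's theorem \cite{Kesten} applies.
In a manifold, let $y=\exp_x(v)$ with $v$ uniform in the ball of radius $r$ in $T_xY$. This kernel is symmetric, by invariance of Liouville
measure. Fix a point $o$, and let $\theta$ be the angle between $v$ and the direction to $o$. Comparison with the hyperbolic law of
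cosines gives
$$e^{-d(o,y)/2}\le e^{-d(o,x)/2}\cdot\sqrt2\,e^{-|v|/2}/\sin(\theta/2).$$
Since $n\ge3$, the function $1/\sin(\theta/2)$ is integrable on the unit sphere. So for large $r=r(n,\eta)$, the positive function
$\psi=e^{-d(o,\cdot)/2}$ satisfies $P\psi\le\eta\psi$, and Schur's test gives the bound on the norm.

We use this bound in the following form. Let $u\in L^1(Y)$, and let $p_j$ be the $j$-step kernel, $j\ge1$. Since $\min(s,t)\le\sqrt{st}$,
\begin{equation}\label{overlap}
\iint p_j(x,y)\min\bigl(|u(x)|,|u(y)|\bigr)\,dx\,dy\le\eta\,\|u\|.
\end{equation}
If $\eta\le1/2$, the identity $|s-t|=s+t-2\min(s,t)$ then gives
\begin{equation}\label{poincare}
\|u\|\le\iint p(x,y)\,|u(x)-u(y)|\,dx\,dy.
\end{equation}

\smallskip

{\noindent \bf unfolding:} Since the action is proper, there is a Borel function $\chi:Z\to[0,1]$ with $\sum_h\chi(h\zeta)=1$. For an
$H$-invariant function $\Phi\ge0$ on $Y\times Z$,
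$$\vol(H\backslash Y)\cdot\mean{\int_Z\Phi(x,\zeta)\,d\zeta}=\int_Z\chi(\zeta)\int_Y\Phi(x,\zeta)\,dx\,d\zeta.$$
Thus a linear inequality between integrals over $Y$, valid for each $\zeta$, gives the same inequality between means of integrals over $Z$.

\smallskip

We can now prove both Linear Bounds.

\begin{proof}
Fix $\eta\le1/2$ and $R$, to be chosen later. In this proof $C$ denotes constants that depend on $Y$, $\delta$, $V$ and $\eta$, but not on $R$, $H$,
the action, or $F$. For admissible $F$, put
$$E=E(F)=\mean{\int p(x,y)\,d(Fx,Fy)\,dy}.$$
This is finite, and $E_r(F)\le C(r)E$. We will find an admissible $F'$ with
\begin{equation}\label{improve}
E(F')\le K\eta E+C(R+E/R).
\end{equation}

For each $\zeta$, the cochain $c_\zeta(x,y)=q_\zeta(Fx,Fy)$ is localized. Let $\tau$ be a positive Borel function on $Z$ with integral at most
$\vol(H\backslash Y)$. By the Filling Inequality there are $u_\zeta\in L^1(Y)$ with
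$$\iint p\,|c_\zeta-du_\zeta|\le C|dc_\zeta|_{r'}+\tau(\zeta).$$
We choose them from a countable dense set, so that they depend measurably on $\zeta$. Define an equivariant function by
$u(x)(\zeta)=\sum_h\chi(h\zeta)\,u_{h\zeta}(hx)$. Convexity, unfolding and (\ref{q2}) give
\begin{equation}\label{edge}
\mean{\int p(x,y)\,\|q(Fx,Fy)-u(y)+u(x)\|\,dy}\le C(R+E/R).
\end{equation}
Unfolding (\ref{poincare}), and using (\ref{q1}) and (\ref{edge}), we get
\begin{equation}\label{size}
\bigl\langle\|u(x)\|\bigr\rangle\le KE+C(R+E/R).
\end{equation}
(We may take $\chi$ supported over a closed Dirichlet domain in the first factor. Then for each $\zeta$ the sum defining $u$ is finite,
so (\ref{poincare}) applies.)

Now choose $x$ uniformly in a fundamental domain, and obtain $y$ from $x$ by one step of the walk. Choose $x_1,\dots,x_4$ independently, each by one
step from a prescribed one of $x$ and $y$. Write $a_i=Fx_i$ and $u_i=u(x_i)$. Because $p$ is symmetric, each pair $(x_i,x_j)$ with $i\ne j$ is
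distributed, modulo $H$, as the endpoints of a walk of two or three steps. Apply (\ref{edge}) to each step, and (\ref{q2}) to the one or two
triangles that join the steps together. We find that
$$\epsilon_{ij}=\|q(a_i,a_j)-u_j+u_i\|$$
has expectation at most $C(R+E/R)$. Moreover,
$$\int_Z\min\bigl(|q(a_1,a_2)|,|q(a_3,a_4)|\bigr)\le\epsilon_{12}+\epsilon_{34}
+\sum_{i\le2<j}\int_Z\min(|u_i|,|u_j|).$$
Unfolding (\ref{overlap}) shows that each term of the last sum has expectation at most $\eta\langle\|u\|\rangle$. By (\ref{q3}) and (\ref{size}),
the expected distance between the centers of $(a_1,a_2,a_3)$ and $(a_1,a_2,a_4)$ is therefore bounded by an expression of the form
$K\eta E+C(R+E/R)$.

A {\em random triple at $x$} is the image under $F$ of three independent steps from $x$, and a {\em random center at $x$} is its center. Change the
vertices of a triple one at a time. It follows that a bound of the same form holds for the mean distance between two independent random centers,
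either both at $x$, or one at $x$ and one at $y$.

Let $F'(x)$ be a point $a$ which minimizes, up to an error of $1$, the expectation of $\rho(a;\cdot)$ on a random triple at $x$. We make this choice
measurably on a bounded fundamental domain, and extend equivariantly. Then $F'$ is admissible. Comparing $F'(x)$ with a random center at $x$, we see
that the expected distance from $F'(x)$ to a random center at $x$ is at most three times the expected distance between two independent ones, plus
$O(\delta)$. The triangle inequality now gives (\ref{improve}).

In (\ref{improve}), first choose $\eta$ so that $K\eta\le1/4$, and then choose $R$ so that $C/R\le1/4$. Then $E(F')\le E(F)/2+CR$. Iterating, we
obtain an admissible $F$ with $E(F)\le3CR$. This bounds $E_1(F)$ and $E_2(F)$ in terms of $Y$, $\delta$ and $V$, and proves the theorem for groups.

For manifolds, take $X=\til N$; the action is proper because the given map is $\pi_1$-injective. With $\varphi$ as in \S~\ref{filling_section}, let
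$\til f(x)$ be the center of mass of the measure $F_*(\varphi(x,a)\,da)$. In a Hadamard manifold, the center of mass is $1$-Lipschitz for the $L^1$
Wasserstein metric \cite[Theorem~6.3]{Sturm}. So $\til f$ is locally Lipschitz, and for almost every $x$ and every $x'\in Y$,
$$|d\til f|(x)\le C\int_{B(x,1)}d(Fa,Fx')\,da.$$
Since $\til f$ is equivariant, it descends to a map $f$ in the given homotopy class. Taking $x'=x$ gives $\int_M|df|\le CE_1(F)\,\vol(M)$.
Alternatively, average over $x'\in B(x,1)$. This ball covers each point of $M$ at most $C\iota^{-n}$ times, so
$|df|\le C\iota^{-n}E_2(F)\,\vol(M)$.
\end{proof}

\begin{remark}
Rigidity is used only through the Filling Inequality, and some such hypothesis is needed. If $\mathrm{Out}(G)$ is infinite, as it is for free groups
and surface groups, the conclusion fails already for $H=G$.
\end{remark}

\section{A sharp inequality}\label{sharp_section}

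If the target has constant curvature, we can use actual totally geodesic disks as cuts, and nothing is lost in the estimates.
Let $f:M\to N$ be a smooth map, with $M$ closed, and let $\til f$ be its lift to universal covers. Let $\area(f)$ be the mean of $|f_*\xi|$ over
all unit simple bivectors $\xi$ tangent to $M$. Let
$$\str(f)=\lim_{T\to\infty}\frac1T\int d\bigl(\til f\gamma_v(0),\til f\gamma_v(T)\bigr)\,dv,$$
where $dv$ is the Liouville probability measure on the unit tangent bundle of $M$, and $\gamma_v$ is a lift of the geodesic tangent to $v$.
The limit exists by subadditivity, and depends only on the homotopy class of $f$. It is the {\em intersection} studied by Croke and Fathi
\cite{Croke_Fathi}, up to normalization.

\begin{lengtharea}
Let $M$ be a closed manifold of dimension $n\ge3$ with curvature at most $-1$, and let $N$ be a complete hyperbolic $n$-manifold.
Every smooth $\pi_1$-injective map $f:M\to N$ satisfies
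$$\str(f)\le\area(f).$$
\end{lengtharea}

Both sides equal $1$ for a local isometry, so the constant cannot be improved.

\begin{proof}
Let $I$ be the isometry group of $\H^n$, with Haar measure normalized to project to the volume of $\H^n$. Let $c_1$ be the mean of $|\omega(v)|$
over unit vectors $v\in\R^n$, for a unit covector $\omega$. Let $c_2$ be the mean of $|\omega(\xi)|$ over unit simple bivectors $\xi$, for a unit
decomposable $2$-form $\omega$.

Fix a hyperplane $\pi$. Let $\psi\ge0$ be a nonzero smooth compactly supported function on $\pi$, extended to $\H^n$ by nearest point projection.
Let $\theta$ be a smooth monotone function of the signed distance to $\pi$, equal to $0$ below $-\epsilon$ and to $1$ above $\epsilon$. The
compactly supported form $\beta=\psi\,d\theta$ is our cut. Its derivative $d\psi\wedge d\theta$ is decomposable, and
$$\|d\beta\|\le\cosh^{n-2}(\epsilon)\int_\pi|d\psi|.$$

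First we bound distances. Let $\sigma$ be any path in $\H^n$, with endpoints $a$ and $a'$. Let $J\subset I$ be the group that preserves $\pi$ and
each of its sides. The integral of $j^*\beta$ over $j\in J$ is a constant multiple $\Psi\,d\theta$ of an exact form. Hence
$$\int_I\Bigl|\int_{g\sigma}\beta\Bigr|\,dg\ge\Psi\int_{J\backslash I}|\theta(ga')-\theta(ga)|\,dg.$$
The last integrand equals $1$ if $g^{-1}\pi$ crosses $[a,a']$ and misses the $\epsilon$-balls about $a$ and $a'$. The hyperplanes meeting an
$\epsilon$-ball have finite measure. By Crofton's formula \cite{Santalo}, $\Psi$ times the measure of the hyperplanes crossing $[a,a']$ is
$c_1d(a,a')\int_\pi\psi$. So
\begin{equation}\label{crofton}
\int_I\Bigl|\int_{g\sigma}\beta\Bigr|\,dg\ge c_1\,d(a,a')\int_\pi\psi-O(1),
\end{equation}
with an error independent of $\sigma$.

Now put $\alpha_g=\til f^*g^*\beta$. Since $f$ is $\pi_1$-injective, $\til f$ is proper, and $\alpha_g$ is compactly supported. The group $\pi_1(M)$
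acts freely on $I$, and the set of $g$ with $\alpha_g\ne0$ has a relatively compact Borel fundamental domain. For $g$ in this domain, define $u_g$ by
the formula in the Cone Inequality, using one fixed point $o$. Extend equivariantly, and put $u_g=0$ if $\alpha_g=0$. By unfolding,
$\int_I|u_g(x)|\,dg$ has finite mean, and
$$\mean{\int_I|\alpha_g-du_g|\,dg}\le\frac1{n-2}\mean{\int_I|d\alpha_g|\,dg}=\frac{\|d\beta\|}{n-2}\,\area(f).$$
For the equality, note that $d\alpha_g$ is decomposable, so $c_2|d\alpha_g|$ is the mean of $|d\alpha_g(\xi)|$ over unit simple $\xi$. On the other hand,
$\int_I|d\alpha_g(\xi)|\,dg=c_2\|d\beta\|\,|f_*\xi|$.

Apply (\ref{crofton}) to $\sigma=\til f\gamma_v|_{[0,T]}$ and integrate over $v$. The terms $du_g$ contribute $O(1)$. Since Liouville measure is
invariant, the terms $\alpha_g-du_g$ contribute at most $c_1T\langle\int_I|\alpha_g-du_g|\,dg\rangle$. Dividing by $c_1T$ and letting $T\to\infty$ gives
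$$\str(f)\int_\pi\psi\le\frac{\cosh^{n-2}(\epsilon)}{n-2}\,\area(f)\int_\pi|d\psi|.$$
Let $\epsilon\to0$, and let $\psi$ approximate the indicator function of a ball in $\pi=\H^{n-1}$. As the radius grows, the ratio of the boundary area
of this ball to its volume tends to $n-2$, and the inequality follows.
\end{proof}

\begin{remark}
The factor $n-2$ appears twice and cancels, but the inequality is false for $n=2$. A diffeomorphism between closed hyperbolic surfaces has
$\area(f)=1$. By a theorem of Thurston (see \cite{Bonahon}), it has $\str(f)>1$ unless it is homotopic to an isometry.
\end{remark}

\end{document}
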